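\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[margin=28mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\gs}{\mathrm{gs}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\tom}{\tilde\omega}

\allowdisplaybreaks

\title{The $L^q$-spectrum of irreducible self-affine measures\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

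\begin{document}
\maketitle

\begin{abstract}
We compute the $L^q$-spectrum of self-affine measures on $\R^d$ which satisfy the strong open set condition and whose linear parts act strongly irreducibly and proximally on all exterior powers. The spectrum exists on an interval $[0,q_0)$ with $q_0>1$, and is given there by a formula which does not involve the translations. Near $q=1$ this is the formula which Falconer obtained for almost all translations. No domination is assumed, and we also compute the spectrum of every orthogonal projection of the measure. An example shows that $q_0$ has to depend on the measure.

The method also gives a result for arbitrary self-affine measures, with no separation or irreducibility: the $L^q$-dimensions converge to the Hausdorff dimension as $q$ decreases to $1$. It follows that the spectrum is differentiable at $q=1$ whenever the Hausdorff and Lyapunov dimensions agree.
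\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Most of what is known about the $L^q$-spectrum of self-affine measures concerns one of two situations. In the first, the maps respect the coordinate axes, as for the box-like measures studied by Fraser \cite{Fraser}. In the second, the translations are chosen at random, and Falconer's formula \cite{Falconer} holds almost surely. The first situation is special, and the second gives no information about any particular measure. For the Hausdorff dimension this gap has been closed: the generic formula holds for every separated system with sufficiently irreducible linear parts \cite{BHR, Rapaport, LPZ}. In this paper we compute the $L^q$-spectrum under the same hypotheses, in every dimension, for all $q$ from $0$ to a point beyond $1$.

The main difficulty lies in the range $q>1$. Here the moment sums are governed by sets of exponentially small measure, about which a formula for the Hausdorff dimension says nothing. We show that such sets are described by ergodic measures on a flag extension of the shift, one family for each of $d$ ranges of scales. These measures need not have any mixing property. However, those which are close to the original Bernoulli measure in relative entropy inherit enough of its irreducibility for us to compute their projections exactly. The others are too unlikely to matter when $q$ is close to $1$.

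The first half of this argument uses no assumptions on the system. We apply it to the differentiability of the spectrum at $q=1$. This was one of the main concerns of \cite{Fraser}, where it was left open for systems containing a map which interchanges the axes.

\subsection{The $L^q$-spectrum}

All logarithms are to base $2$. Let $\mu$ be a compactly supported Borel probability measure on $\R^d$ and let $\mathcal D_N$ be the partition into dyadic cubes of side $2^{-N}$. For $q\geq0$ put
\[
M_N(\mu,q)=\sum_{Q\in\mathcal D_N,\ \mu(Q)>0}\mu(Q)^q .
\]
The \emph{lower and upper $L^q$-spectra} $\underline\tau_\mu(q)$ and $\overline\tau_\mu(q)$ are the lower and upper limits of $N^{-1}\log M_N(\mu,q)$. If they agree we say that the spectrum exists and write $\tau_\mu(q)$. The sign convention is that of \cite{Fraser}. For $q\neq1$ the \emph{$L^q$-dimensions} $\underline D_q(\mu)$ and $\overline D_q(\mu)$ are the lower and upper limits of $\log M_N(\mu,q)/((1-q)N)$. They are non-increasing in $q$.

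Ngai \cite{Ngai} showed that if $\overline\tau_\mu$ is differentiable at $1$, then $\mu$ is exact dimensional with dimension $-\overline\tau_\mu'(1)$. Differentiability is the stronger property. It says that the cubes of atypical mass carry an exponentially small part of the measure.

\subsection{Self-affine measures}

Let $\cI$ be a finite set with at least two elements. Let $S_a(x)=A_ax+v_a$, $a\in\cI$, be an iterated function system (IFS) on $\R^d$, with each $A_a$ invertible and $\|A_a\|<1$, and let $F$ be its attractor. Given a probability vector $p=(p_a)$ with positive entries, the \emph{self-affine measure} is the probability measure satisfying $\mu=\sum_a p_a\,\mu\circ S_a^{-1}$. Feng \cite{Feng} proved that $\mu$ is always exact dimensional, and we write $\dim\mu$ for its dimension.

For planar carpets the $L^q$-spectrum was computed by Feng and Wang \cite{FengWang} and Fraser \cite{Fraser}; see also \cite{FLMY}. Kolossv\'ary \cite{Kolossvary} treated diagonal sponges. For general matrices of norm less than $1/2$, Falconer \cite{Falconer} found the spectrum for $1<q\leq2$ and almost all translations, and asked about other values of $q$. Barral and Feng \cite{BarralFeng} extended his result in several cases. They also observed that his formula cannot hold on all of $(0,1)$, and raised the problem of finding the right one. For specified translations and non-diagonal matrices there are results of Fraser and Kempton \cite{FraserKempton} and of Batsis, K\"aenm\"aki and Kempton \cite{BKK}. These concern dominated planar systems satisfying further conditions. By contrast, for self-similar measures on the line Shmerkin \cite{Shmerkin} found the spectrum for $q>1$ assuming only exponential separation.

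The Hausdorff dimension is much better understood. Under separation and irreducibility it equals the Lyapunov dimension. This is due to B\'ar\'any, Hochman and Rapaport \cite{BHR} for $d=2$, to Rapaport \cite{Rapaport} for $d=3$, and to Li, Pan and Zhang \cite{LPZ} for all $d$. Hochman and Rapaport \cite{HR} allowed overlaps in the plane.

\subsection{Our class of measures and some notation}

\begin{defn}
The IFS satisfies the strong open set condition (SOSC) if there is a bounded open set $\mathcal O$ meeting $F$ such that the sets $S_a(\mathcal O)$ are pairwise disjoint subsets of $\mathcal O$. It satisfies condition $(\star)$ if, for every $1\leq i<d$, the semigroup generated by the maps $\wedge^iA_a$ is strongly irreducible and proximal.
\end{defn}

Here \emph{strongly irreducible} means that no finite union of non-zero proper subspaces is invariant, and \emph{proximal} means that some element has a simple eigenvalue of strictly largest modulus. Condition $(\star)$ holds if the $A_a$ generate a Zariski dense subgroup of $\mathrm{GL}_d(\R)$, and so for almost every choice of matrices.

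For a word $u=a_1\dots a_n$ write $|u|=n$, $S_u=S_{a_1}\circ\dots\circ S_{a_n}$, $A_u=A_{a_1}\cdots A_{a_n}$ and $p_u=p_{a_1}\cdots p_{a_n}$. Let $\alpha_1(u)\geq\dots\geq\alpha_d(u)$ be the singular values of $A_u$. For $s\in[0,d]$ let
\[
\phi^s(u)=\alpha_1(u)\cdots\alpha_{\lfloor s\rfloor}(u)\,\alpha_{\lfloor s\rfloor+1}(u)^{s-\lfloor s\rfloor}
\]
be the singular value function, which is submultiplicative. Fix $0<\chi_{\min}\leq\chi_{\max}$ such that all singular values of all the $A_a$ lie in $[2^{-\chi_{\max}},2^{-\chi_{\min}}]$.

For a sequence $\om$ of letters write $\om|k=\om_0\dots\om_{k-1}$ and $X=X(\om)=\lim_k S_{\om|k}(0)$. Thus $\mu$ is the law of $X$ under the Bernoulli measure $\bp=p^{\mathbb N}$. If $\om$ is two-sided, we write $\om^-=(\om_k)_{k<0}$ and $\om^+=(\om_k)_{k\geq0}$. The shift is $\sigma$. The \emph{Lyapunov exponents} of an ergodic measure are the almost sure limits $\chi_j=\lim_k-k^{-1}\log\alpha_j(\om|k)$, so that $0<\chi_1\leq\dots\leq\chi_d$. We always write $\Lambda_i=\chi_1+\dots+\chi_i$. The values for $\bp$ are denoted by $\chi_j^0$ and $\Lambda_i^0$. The \emph{Lyapunov dimension} $\dim_{\mathrm L}\mu$ is the largest $s\in[0,d]$ with $\Lambda^0_{\lfloor s\rfloor}+(s-\lfloor s\rfloor)\chi^0_{\lfloor s\rfloor+1}\leq H(p)$, where $H$ is Shannon entropy. Finally, $P_U$ is the orthogonal projection onto a subspace $U$.

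\section{Results}

\subsection{The moment scaling functions $\Gamma_m(q)$}

We define numbers $s_1(q),\dots,s_d(q)$, one for each singular direction. Put
\[
\Phi_n(s,q)=\sum_{|u|=n}p_u^q\,\phi^s(u)^{1-q}.
\]
\emph{Falconer's exponent} $d_q$ is the supremum of those $s\in[0,d]$ for which $\sum_n\Phi_n(s,q)$ converges (if $q>1$) or diverges (if $q<1$). For $q>1$ let
\[
s_j(q)=\min\{1,\max\{0,d_q-j+1\}\}.
\]

For $0\leq q<1$ a different definition is needed. Let $\mathcal B$ be the set of all probability vectors $\eta$ with positive entries on $\cI^n$, for any $n\geq1$. Put $h(\eta)=H(\eta)/n$ and $L(\eta)=-n^{-1}\sum_u\eta_u\log p_u$. Let $\chi_j(\eta)$ be the Lyapunov exponents, per letter, of a concatenation of independent words with law $\eta$. With $\kappa=q/(1-q)$, define recursively
\begin{equation}\label{defs}
s_i(q)=\sup_{\eta\in\mathcal B}\ \frac{\min\{h(\eta),\Lambda_i(\eta)\}-\kappa\big(L(\eta)-h(\eta)\big)-\sum_{j<i}s_j(q)\chi_j(\eta)}{\chi_i(\eta)} .
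\end{equation}
In both cases set
\[
\Gamma_m(q)=(1-q)\big(s_1(q)+\dots+s_m(q)\big)\qquad(1\leq m\leq d),
\]
and let $\Gamma_m(1)=0$. These functions depend only on the matrices and the probabilities. For $q<1$ they can also be expressed through modified singular value functions.

\begin{prop}\label{closed}
Assume $(\star)$ and let $0<q<1$.
\begin{itemize}
\item[(1)] For all real $r,c_1,\dots,c_i$ the limit
\[
\mathcal P(r;c_1,\dots,c_i)=\lim_{n\to\infty}\frac1n\log\sum_{|u|=n}p_u^r\prod_{j\leq i}\alpha_j(u)^{1-rc_j}
\]
exists. Define $c_i$ recursively as the largest number for which $\min_{q\leq r\leq1}\mathcal P(r;c_1,\dots,c_i)\leq0$. Then $\Gamma_m(q)=m-q(c_1+\dots+c_m)$.
\item[(2)] If $q$ is sufficiently close to $1$, then $\Gamma_m(q)=(1-q)\min\{m,d_q\}$.
\end{itemize}
\end{prop}

Proposition \ref{closed} is proved in Section \ref{closedproof}. A comparable optimisation in $r$ occurs for overlapping self-similar measures in \cite{BarralFeng2}.

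\subsection{$L^q$-spectra for our class of self-affine measures}

The following is the main result of the paper.

\begin{thm}\label{main}
Let $\mu$ be a self-affine measure on $\R^d$ whose IFS satisfies $(\star)$ and the SOSC. There is $q_0>1$ such that, for every $q\in[0,q_0)$,
\[
\tau_\mu(q)=\Gamma_d(q).
\]
Moreover, $\tau_{P_U\mu}(q)=\Gamma_m(q)$ for every such $q$ and every subspace $U$ of dimension $m\geq1$. In particular, for $1<q<q_0$,
\[
\tau_\mu(q)=(1-q)\,d_q\qquad\text{and}\qquad\tau_{P_U\mu}(q)=(1-q)\min\{m,d_q\}.
\]
\end{thm}

Theorem \ref{main} is proved in Section \ref{mainproof}. Together with Proposition \ref{closed}, it shows that Falconer's formula holds on a neighbourhood of $q=1$ for every choice of translations satisfying the SOSC. The existence of the limits is part of the assertion.

\subsection{Differentiability at $q=1$}

The next theorem has no hypotheses on the IFS. For self-similar measures it is due to Shmerkin and Solomyak \cite{SS}.

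\begin{thm}\label{right}
For every self-affine measure $\mu$ on $\R^d$,
\[
\lim_{q\downarrow1}\underline D_q(\mu)=\lim_{q\downarrow1}\overline D_q(\mu)=\dim\mu .
\]
\end{thm}

By Markov's inequality, this makes one half of Feng's theorem on exact dimensionality quantitative. For each $\eps>0$, the cubes $Q\in\mathcal D_N$ with $\mu(Q)\geq2^{-N(\dim\mu-\eps)}$ have exponentially small total mass.

\begin{cor}\label{diff}
If $\mu$ is a self-affine measure with $\dim\mu=\dim_{\mathrm L}\mu$, then $\underline\tau_\mu$ and $\overline\tau_\mu$ are differentiable at $1$, with derivative $-\dim\mu$.
\end{cor}

Both results are proved in Section \ref{diffproof}. The corollary applies to the measures in Theorem \ref{main} and to the overlapping measures of \cite{HR}. It also applies to the case left open in \cite{Fraser}, that of box-like measures with the rectangular open set condition and a map which interchanges the axes. There the two axes are contracted at the same rate $\chi=-\frac12\sum_ap_a\log|\det A_a|$. Typical rectangles of level $n$ have disjoint interiors and both sides of length $2^{-\chi n+o(n)}$, so $\dim\mu=H(p)/\chi=\dim_{\mathrm L}\mu$. Hence $\tau_\mu'(1)=-H(p)/\chi$, with no assumption on the spectra of the projections.

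\subsection{Projections of ergodic measures}\label{ergodicsection}

The proof of Theorem \ref{main} requires a projection theorem for general ergodic measures. Let $\eta$ be an ergodic measure on $\cI^{\mathbb Z}$. If $\chi_i<\chi_{i+1}$, then by Oseledets' theorem the vectors $v$ for which $A_{\om_{-n}}\cdots A_{\om_{-1}}v$ decays at exponential rate at least $\chi_{i+1}$ form a subspace of codimension $i$. Let $W^i(\om^-)$ be its orthogonal complement, and let $W^0=\{0\}$ and $W^d=\R^d$. The \emph{projection entropies} are
\[
h_i(\eta)=H_\eta(\om_0\mid\om^-)-H_\eta\big(\om_0\mid\om^-,P_{W^i(\om^-)}X\big).
\]
They determine the dimensions of the projections; see Theorem \ref{feng}. Let $\xi_i(\om^-)$ be a unit vector spanning $\wedge^iW^i(\om^-)$.

\begin{defn}
The measure $\eta$ is non-degenerate if $\chi_1<\dots<\chi_d$ and, for each $1\leq i<d$, there is no measurable choice of a unit vector $\zeta(\om^+)\in\wedge^i\R^d$ such that $\langle\zeta(\om^+),\xi_i(\om^-)\rangle=0$ almost surely.
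\end{defn}

\begin{thm}\label{ergodic}
For any IFS and any non-degenerate ergodic measure $\eta$,
\[
h_i(\eta)=\min\{h_d(\eta),\Lambda_i(\eta)\}\qquad(1\leq i\leq d).
\]
\end{thm}

Theorem \ref{ergodic} is proved in Section \ref{ergodicproof}. For Bernoulli measures it follows from the projection theorem of Li, Pan and Zhang \cite{LPZ}. We borrow their strategy of comparing the projections associated with two nearby pasts, with the fibre measures supplying the increase in entropy. That strategy goes back to Wu \cite{Wu}. Our implementation is different, and does not need the past and the future to be independent.

\subsection{The problem of large $q$}

We do not determine the spectrum for $q\geq q_0$. Some restriction on $q$ is necessary: Section \ref{example} gives, for each $q>1$, a measure satisfying $(\star)$ and the SOSC for which Falconer's formula fails at $q$.

\begin{ques}
Under $(\star)$ and the SOSC, does $\tau_\mu(q)$ exist for every $q>1$?
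\end{ques}

\section{An example}\label{example}

Fix $q>1$. Consider the planar maps
\[
S_1(x,y)=\big(\tfrac x4,\tfrac y8\big),\qquad S_2(x,y)=\big(\tfrac x4,\tfrac y8+\tfrac12\big),\qquad S_3(x,y)=\big(\tfrac x4+\tfrac y8+\tfrac12,\ \tfrac x8+\tfrac y4+\tfrac12\big),
\]
with probabilities $(\frac{1-\eps}2,\frac{1-\eps}2,\eps)$, where $0<\eps\leq\frac12$. They send the unit square to disjoint subsets of itself, and the SOSC holds. The matrix $A_1$ is proximal, and a finite union of lines which it preserves consists of coordinate axes. Since $A_3$ maps neither axis to an axis, $(\star)$ holds.

All the matrices have non-negative entries and upper left entry $\frac14$, so $\alpha_1(u)\geq4^{-|u|}$. Also $\sum_ap_a^q\leq2^{1-q}$. Hence $d_q\geq\frac12$. On the other hand, the words in $\{1,2\}^{3n}$ have total weight $(1-\eps)^{3n}$, and the corresponding pieces of $F$ are covered by $2^{2n}$ squares of side $2^{-6n}$. H\"older's inequality gives $M_{6n}(\mu,q)\geq c\,(1-\eps)^{3nq}\,2^{2n(1-q)}$ for some $c>0$, and so
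\[
\overline D_q(\mu)\leq\frac13-\frac{q\log(1-\eps)}{2(q-1)} .
\]
This is less than $d_q$ when $\eps$ is small.

\section{Preliminary results, notation and some inequalities}

\subsection{Moment sums and entropy}

We write $H(\cdot\mid\cdot)$ for conditional entropy, $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information and $\KL(\cdot\|\cdot)$ for relative entropy. For probability measures $\rho,\rho'$ and an event $G$ we have the standard inequality
\begin{equation}\label{event}
\rho(G)\log\frac1{\rho'(G)}\leq\KL(\rho\|\rho')+1 .
\end{equation}
Given a subspace $U$, let $Q_N=Q_N(\om)$ be the cube of $\mathcal D_N$ containing $P_UX$.

\begin{lma}\label{gibbs}
For $q\geq0$,
\[
\log M_N(P_U\mu,q)=\max_\rho\big\{(1-q)H_\rho(Q_N)-q\,\KL(\rho\|\bp)\big\},
\]
where $\rho$ ranges over the probability measures on $\cI^{\mathbb N}$ with $\KL(\rho\|\bp)<\infty$.
\end{lma}

\begin{proof}
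Let $\rho_Q$ and $\mu_Q$ be the probabilities of $\{Q_N=Q\}$ under $\rho$ and $\bp$. Since $\KL(\rho\|\bp)\geq\sum\rho_Q\log(\rho_Q/\mu_Q)$, the expression in braces is at most $\sum\rho_Q\log(\mu_Q^q/\rho_Q)\leq\log\sum\mu_Q^q$. Equality holds when $d\rho/d\bp$ is proportional to $\mu_{Q_N}^{q-1}$.
\end{proof}

The following covering estimate is due to Falconer \cite{Falconer}. It holds for every IFS.

\begin{lma}\label{cover}
Let $s\in(0,d]$ and $n\geq1$. If $q>1$ and $\Phi_n(s,q)\geq1$, or if $0<q<1$ and $\Phi_n(s,q)\leq1$, then $\overline D_q(\mu)\leq s$.
\end{lma}

\begin{proof}
Stop each sequence at the first multiple of $n$ at which $\alpha_{\lceil s\rceil}\leq2^{-N}$, and let $\mathcal C$ be the set of stopped words. For $u\in\mathcal C$ the set $S_u(F)$ meets $O(2^{sN}\phi^s(u))$ cubes of $\mathcal D_N$. If $q>1$, superadditivity of $t\mapsto t^q$ and H\"older's inequality give
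\[
M_N(\mu,q)\geq c\,2^{sN(1-q)}\sum_{u\in\mathcal C}p_u^q\phi^s(u)^{1-q}.
\]
The last sum is at least $1$, because its terms are supermultiplicative. If $q<1$, every inequality is reversed.
\end{proof}

\subsection{Random matrix products}

\begin{lma}\label{rmp}
Let $B_n$ be the product of $n$ independent matrices, each chosen from a finite set of invertible matrices according to a fixed positive probability vector. Let $\lambda=\lim n^{-1}\E\log\|B_n\|$ and $\eps>0$.
\begin{itemize}
\item[(1)] If the set is irreducible, there is $c>0$ such that $\Prob\big(\big|\log|B_nv|-n\lambda\big|>\eps n\big)\leq2^{-cn}$ for all large $n$, uniformly over unit vectors $v$. The same holds with $\|B_n\|$ in place of $|B_nv|$.
\item[(2)] In all cases there is $c>0$ such that $\Prob\big(\log\|B_n\|<(\lambda-\eps)n\big)\leq2^{-cn}$ for all large $n$.
\item[(3)] If the set generates a strongly irreducible and proximal semigroup, then $\lambda$ is a simple Lyapunov exponent. Moreover, for each large $\ell$ there is $c>0$ such that $\Prob(|\langle f,B_\ell v\rangle|<c)\leq\eps$ for all unit vectors $f$ and $v$.
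\end{itemize}
\end{lma}

\begin{proof}
These facts are classical. In (1), every stationary measure on projective space has drift $\lambda$ by \cite{FurstenbergKifer}. Hence $n^{-1}\E\log|B_nv|\to\lambda$ uniformly in $v$, and Azuma's inequality applied to long blocks gives the estimate. For (2), put the matrices in block triangular form with irreducible diagonal blocks. One of these blocks has top exponent $\lambda$, by \cite{FurstenbergKifer}, and (1) applies to it. For (3), see \cite[Part A, Chapter III]{BL}. It is shown there that $\lambda$ is simple, and that the law of the direction of $B_nv$ converges, uniformly in $v$, to a measure which vanishes on hyperplanes. The estimate follows by compactness.
\end{proof}

Condition $(\star)$ passes to the transposed matrices. It also passes to the iterated system $\{S_u\}_{|u|=n}$. Indeed, powers of proximal elements are proximal, and if a finite union $\mathcal V$ of subspaces is invariant under the words of length $n$, then $\bigcup_{|u|<n}(\wedge^iA_u)\mathcal V$ is invariant under all words. The SOSC passes to iterates too.

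\subsection{The Ledrappier--Young formula}

We use the following theorem of Feng, stated in the notation of Section \ref{ergodicsection}.

\begin{thm}[{\cite[Theorems 1.2--1.4]{Feng}}]\label{feng}
Let $\eta$ be an ergodic measure on $\cI^{\mathbb Z}$. Let $i_1<\dots<i_{r-1}$ be the indices $i$ with $\chi_i<\chi_{i+1}$, let $i_0=0$ and $i_r=d$, and put $\gamma_l=(h_{i_l}-h_{i_{l-1}})/\chi_{i_l}$. The law of $X$ is exact dimensional with dimension $\gamma_1+\dots+\gamma_r$. For $0\leq k<l\leq r$, the conditional law of $P_{W^{i_l}}X$ given $(\om^-,P_{W^{i_k}}X)$ is almost surely exact dimensional with dimension $\gamma_{k+1}+\dots+\gamma_l$.
\end{thm}

Recall that the dimension of a compactly supported exact dimensional measure is also its entropy dimension, and its almost sure local dimension along dyadic cubes.

\subsection{The flag extension}

Let $\Omega$ be the compact space of pairs $(\om,W)$, where $\om\in\cI^{\mathbb Z}$ and $W=(W^0\subset\dots\subset W^d)$ is a full flag in $\R^d$. Define a homeomorphism of $\Omega$ by
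\[
T(\om,W)=(\sigma\om,A_{\om_0}^{\top}W).
\]
Let $2^{-\lambda_i(\om,W)}$ be the factor by which $A_{\om_0}^\top$ multiplies $i$-dimensional volume on $W^i$. Note that $\chi_{\min}\leq\lambda_i-\lambda_{i-1}\leq\chi_{\max}$. For a $T$-invariant probability measure $\nu$ put
\begin{gather*}
L(\nu)=-\int\log p_{\om_0}\,d\nu,\qquad\Lambda_i(\nu)=\int\lambda_i\,d\nu,\qquad\chi_i(\nu)=\Lambda_i(\nu)-\Lambda_{i-1}(\nu),\\
h(\nu)=H_\nu(\om_0\mid\om^-,W),\qquad h_i(\nu)=h(\nu)-H_\nu(\om_0\mid\om^-,W,P_{W^i}X).
\end{gather*}
We extend these quantities to finite invariant measures by homogeneity, and write $\|\nu\|$ for the total mass. Each quantity is the integral of its values on the ergodic components. For the entropies this is because backward Birkhoff averages of continuous functions, and hence the component, are determined by $(\om^-,W)$.

The conditional law of $\om|n$ given $(\om^-,W)$ has mean relative entropy $n(L(\nu)-h(\nu))$ with respect to $(p_u)_{|u|=n}$. Thus $L\geq h$, with equality exactly when $\om_0$ has law $p$ and is independent of $(\om^-,W)$.

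\begin{lma}\label{osel}
Let $\nu$ be ergodic, with marginal $\eta$ on $\cI^{\mathbb Z}$. Then $\Lambda_i(\nu)$ is a sum of $i$ of the exponents $\chi_j(\eta)$, with distinct indices. If $\Lambda_i(\nu)=\Lambda_i(\eta)$ and $\chi_i(\eta)<\chi_{i+1}(\eta)$, then $W^i=W^i(\om^-)$ almost surely.
\end{lma}

\begin{proof}
By Birkhoff's theorem, the line $\wedge^iW^i$ grows at rate $\Lambda_i(\nu)$ under $\wedge^i(A_{\om_{-1}}^\top\cdots A_{\om_{-n}}^\top)^{-1}$. By Oseledets' theorem the possible rates are the stated sums. If $\chi_i(\eta)<\chi_{i+1}(\eta)$, the least of them is attained only on the line $\wedge^iW^i(\om^-)$.
\end{proof}

\section{Proof of Theorem \ref{ergodic}}\label{ergodicproof}

\subsection{A lemma on sums}

For a real random variable $y$ and $j\in\mathbb Z$ write $y_{(j)}=\lfloor2^jy\rfloor$. For a discrete random variable $Y$ and a $\sigma$-algebra $\cA$, let
\[
\gs(Y\mid\cA)=\E\max_c\Prob(Y=c\mid\cA)
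\]
be the best probability of guessing $Y$ from $\cA$. It increases with $\cA$. It is multiplied by at most $C$ if we also condition on a variable which takes at most $C$ values given $\cA$. By Pinsker's inequality,
\begin{equation}\label{pinsker}
\gs(Y\mid\cA\vee\cA')\leq\gs(Y\mid\cA)+I(Y;\cA'\mid\cA)^{1/2}.
\end{equation}

The next lemma says that if $z$ and $y+z$ are both almost independent of $y$, and $y$ is spread out at most scales, then $z$ has almost full entropy. It is closely related to Hochman's inverse theorem \cite{Hochman} and to the entropy increase theorem of \cite{Wu}. We give a direct proof.

\begin{lma}\label{sums}
Let $y,z$ be bounded real random variables and $\cA$ a $\sigma$-algebra, all depending on an integer $J$ which tends to infinity. Suppose that
\begin{itemize}
\item[(1)] $I(y_{(J)};z_{(J)}\mid\cA)+I(y_{(J)};(y+z)_{(J)}\mid\cA)=o(J)$;
\item[(2)] $\displaystyle\lim_{M\to\infty}\limsup_{J\to\infty}\frac1J\sum_{j=0}^{J-1}\gs(y_{(j+M)}\mid\cA,y_{(j)})=0$.
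\end{itemize}
Then $H(z_{(J)}\mid\cA)\geq J-o(J)$.
\end{lma}

\begin{proof}
We first prove a statement at a single scale. There is an absolute constant $C$ with the following property. For all $M,R\in\mathbb N$ there are $K\in\mathbb N$ and $\delta>0$ such that, if
\begin{equation}\label{single}
y_{(0)}\text{ is constant},\qquad\max_c\Prob(y_{(M)}=c)\leq\tfrac16,\qquad I(y_{(K)};z_{(K)})+I(y_{(K)};(y+z)_{(K)})\leq\delta,
\end{equation}
then $H(z_{(0)}\mid z_{(-R)})\geq R-C$.

For a signed measure $\vartheta$ on $\R$ let $\|\vartheta\|_*=\|\vartheta*1_{[0,1]}\|_{L^1}$, and let $\vartheta^t$ be its translate by $t$. This seminorm is translation invariant and is bounded by total variation. Moving the mass of a probability measure by at most $r$ changes it by at most $2r$ in $\|\cdot\|_*$. Let $\vartheta$ and $\vartheta'$ be the laws of $z$ and $y+z$. By Pinsker's inequality, their conditional laws given $y_{(K)}$ are at mean distance $O(\sqrt\delta+2^{-K})$ from $\vartheta$ and $\vartheta'$. The second conditional law is within $O(2^{-K})$ of the translate of the first by $y$. Hence
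\[
\E\|\vartheta^y-\vartheta'\|_*\leq\eps,\qquad\text{where }\eps=O(\sqrt\delta+2^{-K}).
\]
If $y'$ is an independent copy of $y$, then $\E\|\vartheta^{y-y'}-\vartheta\|_*\leq2\eps$ and $\Prob(|y-y'|\geq2^{-M})\geq\frac12$. So there is $t\in[2^{-M},1]$ with $\|\vartheta^t-\vartheta\|_*\leq4\eps$. Let $\upsilon$ be the uniform distribution on the multiples of $t$ in $[0,2^R]$. Then $\|\upsilon*\vartheta-\vartheta\|_*\leq2^{M+R+2}\eps$.

Consider the entropy at scale $1$ conditioned on scale $2^R$. Every translate of $\upsilon*1_{[0,1]}$ lies in an interval of length $2^R+1$ and gives mass $O(2^{-R})$ to unit intervals, so for such a translate this entropy is at least $R-O(1)$. By concavity the same holds for $\vartheta*\upsilon*1_{[0,1]}$. The conditional entropy of a variable with $2^R$ values is uniformly continuous in total variation. So the bound also holds for $\vartheta*1_{[0,1]}$, once $\eps$ is small in terms of $M$ and $R$. Removing the convolution costs $O(1)$, and the statement is proved.

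Now fix $M$ and $R>C$. By the chain rule,
\[
\sum_{j=0}^{J-K}I(y_{(j+K)};z_{(j+K)}\mid\cA,y_{(j)})\leq K\,I(y_{(J)};z_{(J)}\mid\cA)=o(J),
\]
and similarly for $y+z$. Choose $j$ uniformly from $\{0,\dots,J-K\}$. By (2) and Markov's inequality, the conditional law of $(2^jy,2^jz)$ given $(\cA,y_{(j)})$ satisfies \eqref{single} with probability at least $1-\eps_M-o(1)$, where $\eps_M\to0$ as $M\to\infty$. Therefore
\[
R\,H(z_{(J)}\mid\cA)\geq\sum_{j=0}^{J-K}H(z_{(j)}\mid z_{(j-R)},\cA)\geq(R-C)(1-\eps_M-o(1))J .
\]
Since $M$ and $R$ can be arbitrarily large, the lemma follows.
\end{proof}

\subsection{Coordinates}

Let $\eta$ be non-degenerate. Choose an orthonormal basis $e_1,\dots,e_d$, measurable in $\om^-$, such that $e_1,\dots,e_j$ span $W^j(\om^-)$. Put $x_j=\langle X,e_j\rangle$. The flag is equivariant, so the matrix of $A_{\om|k}^\top$ from the basis $(e_j)$ to the basis $(e_j\circ\sigma^k)$ is triangular. The modulus of its $j$th diagonal entry is a product of $k$ factors in $[2^{-\chi_{\max}},2^{-\chi_{\min}}]$, and is almost surely $2^{-\chi_jk+o(k)}$.

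By Theorem \ref{feng}, $\gamma_j=(h_j-h_{j-1})/\chi_j$ is the dimension of the law of $x_j$ given $(\om^-,x_1,\dots,x_{j-1})$. In particular $\gamma_j\in[0,1]$. Since $h_i=\sum_{j\leq i}\gamma_j\chi_j$, Theorem \ref{ergodic} follows if we show that
\begin{equation}\label{goal}
\gamma_{i+1}>0\quad\Longrightarrow\quad\gamma_i=1 .
\end{equation}
From now on $n$ is a large integer, and $[x]_t=x_{(\lfloor tn\rfloor)}$. We write $\eta(Y\mid\cdots)$ for the conditional probability of the value actually taken by $Y$.

\begin{lma}\label{boxes}
If $t_1\geq\dots\geq t_k\geq0$, then $-n^{-1}\log\eta\big([x_1]_{t_1},\dots,[x_k]_{t_k}\mid\om^-\big)\to\sum_{j\leq k}\gamma_jt_j$ in $L^1(\eta)$.
\end{lma}

\begin{proof}
It is enough to show that $I_j/n\to\gamma_jt_j$ in $L^1$, where
\[
I_j=-\log\eta\big([x_j]_{t_j}\mid\om^-,[x_1]_{t_1},\dots,[x_{j-1}]_{t_{j-1}}\big).
\]
Define $I_j'$ in the same way, but conditioning on the exact values of $x_1,\dots,x_{j-1}$. By Theorem \ref{feng}, $I_j'/n\to\gamma_jt_j$ almost surely. Also $\eta(I_j\leq I_j'-K)\leq2^{-K}$ for every $K$, as one sees by summing over the values of $[x_j]_{t_j}$. So $I_j/n\geq\gamma_jt_j-o(1)$ in probability.

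In the other direction, $t_l\geq t_j$ for $l<j$, and so
\[
\E I_j\leq H\big([x_1]_{t_j},\dots,[x_j]_{t_j}\mid\om^-\big)-H\big([x_1]_{t_j},\dots,[x_{j-1}]_{t_j}\mid\om^-\big)=\gamma_jt_jn+o(n),
\]
again by Theorem \ref{feng}. As $I_j\geq0$, the two bounds give convergence in $L^1$.
\end{proof}

\subsection{Proof of \eqref{goal}}

Fix $i$ with $\gamma_{i+1}>0$. Let $\Delta=\chi_{i+1}-\chi_i$, and let $2\eps$ be the smallest gap between consecutive exponents. Put $N=\lceil(\Delta+\eps)n/\chi_{\min}\rceil$. Let $\om$ and $\tom$ each have law $\eta$, agree at the positions $-n\leq k<N$, and be conditionally independent given this common block. Objects built from $\tom$ carry a tilde. Then $|X-\tilde X|=O(2^{-(\Delta+\eps)n})$. Writing $\tom_{<-n}=(\tom_k)_{k<-n}$, conditional independence gives
\begin{equation}\label{littleinfo}
I(\om;\tom_{<-n})=H_\eta\big(\om|(n+N)\big)-(n+N)H_\eta(\om_0\mid\om^-)=o(n).
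\end{equation}
Let $\cG$ be the $\sigma$-algebra generated by $\om^-$ and $\tom^-$, and let $b_{jl}=\langle\tilde e_j,e_l\rangle$. The orthogonal matrix $b$ is $\cG$-measurable. Below, the terms $o(n)$ have deterministic bounds.

\medskip\noindent\textbf{Step 1: the angle between the two flags.} We claim that there is $c>0$ such that, for large $n$, the event $G\in\cG$ on which
\begin{equation}\label{angles}
|b_{jl}|\leq2^{-|\chi_j-\chi_l|n+o(n)}\ \text{ for all }j,l,\qquad\text{and}\qquad|b_{i,i+1}|\geq2^{-\Delta n-o(n)},
\end{equation}
has probability at least $c$.

Let $B=A_{\om_{-1}}^\top\cdots A_{\om_{-n}}^\top$, which is the same for $\om$ and $\tom$, and let $f_1,\dots,f_d$ be its left singular vectors. With probability tending to $1$, its singular values are $2^{-\chi_jn+o(n)}$ and it multiplies volume on $B^{-1}W^j(\om^-)$ by $2^{-\Lambda_jn+o(n)}$. Its least singular value on this subspace is then at least $2^{-\chi_jn-o(n)}$. So $e_j=Bv$ with $|v|\leq2^{\chi_jn+o(n)}$, which gives
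\[
|\langle e_j,f_l\rangle|\leq2^{(\chi_j-\chi_l)n+o(n)}\qquad\text{for all }j,l.
\]
The same holds for $\tilde e_j$. These bounds say that the matrix has norm $2^{o(n)}$ after conjugation by $\mathrm{diag}(2^{\chi_jn})$. Among matrices of determinant $\pm1$ they are therefore preserved by products and inverses. So they hold for $b$ and for $b^\top=b^{-1}$, which is the first part of \eqref{angles}.

For the second part let $e'=e_1\wedge\dots\wedge e_{i-1}\wedge e_{i+1}$ and $\zeta=(\wedge^iB)^\top e'$. These depend only on $\om$. Let $\xi'$ be the value of $\xi_i$ at the sequence $\sigma^{-n}\tom$. Then
\[
|\langle\tilde\xi_i,e'\rangle|=\frac{|\langle\xi',\zeta\rangle|}{|(\wedge^iB)\xi'|}.
\]
With probability tending to $1$, the denominator is $2^{-\Lambda_in+o(n)}$. Also $|\zeta|\geq2^{-(\Lambda_i+\Delta)n-o(n)}$, because one coordinate of $\zeta$ is the principal minor of the triangular matrix of $B$ with indices $1,\dots,i-1,i+1$. Given $\om$, the sequence $\sigma^{-n}\tom$ has law $\eta$ conditioned on its coordinates $0,\dots,n+N-1$. Writing $\lambda_{\min}$ for the least eigenvalue, we obtain from martingale convergence that
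\[
\E\,\frac{\langle\xi',\zeta\rangle^2}{|\zeta|^2}\ \geq\ \E\,\lambda_{\min}\Big(\E\big[\xi_i\otimes\xi_i\ \big|\ \om|(n+N)\big]\Big)\ \longrightarrow\ \E\,\lambda_{\min}\Big(\E\big[\xi_i\otimes\xi_i\mid\om^+\big]\Big).
\]
The limit is positive, since otherwise a measurable unit vector in the kernel would contradict non-degeneracy. Hence $|\langle\tilde\xi_i,e'\rangle|\geq2^{-\Delta n-o(n)}$ with probability bounded away from $0$. Now $\pm\langle\tilde\xi_i,e'\rangle$ is the minor of $b$ with rows $1,\dots,i$ and columns $1,\dots,i-1,i+1$. Expand it along the last column. The cofactors have modulus at most $1$, and $|b_{j,i+1}|\leq2^{-(\Delta+2\eps)n+o(n)}$ for $j<i$. This proves the claim.

\medskip\noindent\textbf{Step 2: approximate independence.} Put
\[
V=\big([x_1]_{\Delta+\eps},\dots,[x_{i-1}]_{\Delta+\eps},[x_i]_\Delta\big),\qquad Z=[x_i]_{\Delta+\eps},\qquad Y=[x_{i+1}]_\eps .
\]
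Lemma \ref{boxes} gives the entropies of $V$, $(V,Z)$, $(V,Y)$ and $(V,Z,Y)$ conditioned on $\om^-$. It shows that $I(Y;Z\mid\om^-,V)=o(n)$. By \eqref{littleinfo} and symmetry,
\begin{equation}\label{indep}
I(Y;Z\mid\cG,V)=o(n)\qquad\text{and}\qquad I(\tilde Y;\tilde Z\mid\cG,\tilde V)=o(n).
\end{equation}
Both estimates remain true after conditioning on $G$, since $G\in\cG$ has probability at least $c$.

We have $\tilde x_j=\sum_lb_{jl}x_l+O(2^{-(\Delta+\eps)n})$. On $G$ we have $|b_{jj}|\to1$, and \eqref{angles} yields
\begin{align*}
\tilde x_j&=w_j+O(2^{-(\Delta+\eps)n})\qquad(j<i),\\
\tilde x_i&=w_i+b_{ii}x_i+b_{i,i+1}x_{i+1}+O(2^{-(\Delta+\eps)n}),\\
\tilde x_{i+1}&=b_{i+1,i+1}x_{i+1}+O(2^{-\eps n}),
\end{align*}
where the $w_j$ are determined by $\cG$ and $V$. In particular $\tilde V$ takes $2^{o(n)}$ values given $(\cG,V)$. By the same argument with $b^\top$, the variable $V$ takes $2^{o(n)}$ values given $(\cG,\tilde V)$. So we may replace $\tilde V$ by $V$ in \eqref{indep}.

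On the probability space conditioned on $G$, set
\[
y=x_{i+1},\qquad z=\frac{b_{ii}}{b_{i,i+1}}\,x_i,\qquad J=\lfloor\eps n\rfloor,
\]
and let $\cA$ be generated by $\cG$ and $V$. Then $y_{(J)}=Y$. Since $|b_{i,i+1}|=2^{-\Delta n+o(n)}$, in each of the pairs
\[
(z_{(J)},Z),\qquad((y+z)_{(J)},\tilde Z),\qquad(y_{(J)},\tilde Y)
\]
either variable determines the other, given $\cA$, up to $2^{o(n)}$ possibilities. Thus \eqref{indep} gives hypothesis (1) of Lemma \ref{sums}.

\medskip\noindent\textbf{Step 3: the variable $y$ is spread out.} For the moment we do not condition on $G$. Let $\mathcal E_k$ be generated by $(\om_l)_{l<k}$ and $x_1,\dots,x_i$. We have $X=S_{\om|k}(X\circ\sigma^k)$, and this map is triangular in our coordinates. Hence $\mathcal E_k=\sigma^{-k}\mathcal E_0$, and
\[
y=\pm r_k\cdot(y\circ\sigma^k)+(\text{an }\mathcal E_k\text{-measurable term}),
\]
where $\pm r_k$ is the $(i+1)$th diagonal entry, which is $\mathcal E_k$-measurable. Let $F_M$ be the supremum of the conditional probabilities, given $\mathcal E_0$, that $y$ lies in an interval of length $2^{\chi_{\max}-M}$. Since $\gamma_{i+1}>0$, the conditional law of $y$ has no atoms, and so $\E F_M\to0$.

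Let $k(j)$ be the first $k\geq0$ with $r_k\leq2^{-j}$. It is a stopping time, and $r_{k(j)}\geq2^{-j-\chi_{\max}}$. Given $\mathcal E_{k(j)}$, the variable $y_{(j)}$ takes $O(1)$ values, and each value of $y_{(j+M)}$ has probability at most $F_M\circ\sigma^{k(j)}$. For $j<J$ we have $k(j)=O(J)$, and each value of $k(j)$ arises from $O(1)$ values of $j$. As $(\om^-,V)$ is $\mathcal E_0$-measurable, it follows that
\[
\sum_{j<J}\gs(y_{(j+M)}\mid\om^-,V,y_{(j)})\leq O(1)\sum_{j<J}\E\big[F_M\circ\sigma^{k(j)}\big]\leq O(J)\,\E F_M .
\]
By the chain rule and \eqref{littleinfo}, $\sum_{j<J}I(y_{(j+M)};\tom_{<-n}\mid\om^-,V,y_{(j)})\leq M\cdot o(n)$. By \eqref{pinsker}, replacing $\om^-$ by $\cG$ therefore adds $o(n)$ to the displayed sum. Conditioning on $G$ multiplies it by at most $1/c$. This gives hypothesis (2).

\medskip\noindent\textbf{Step 4: conclusion.} Lemma \ref{sums} shows that, conditioned on $G$, we have $H(Z\mid\cG,V)\geq\eps n-o(n)$. By Gibbs' inequality this entropy is at most
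\[
\E\big[-\log\eta(Z\mid\om^-,V)\ \big|\ G\big]=\gamma_i\eps n+o(n),
\]
where we used the $L^1$ convergence in Lemma \ref{boxes}. Hence $\gamma_i=1$. \hfill\qed

\section{Proof of Theorem \ref{main}}\label{mainproof}

\subsection{Two key estimates}

The first estimate concerns ergodic measures which are close to $\bp$ in relative entropy.

\begin{prop}\label{near}
Assume $(\star)$ and the SOSC. There is $\delta>0$ with the following property. If $\nu$ is an ergodic probability measure on $\Omega$ with marginal $\eta$, and $L(\nu)-h(\nu)<\delta$, then $h(\nu)$ is the entropy of $\eta$, and for all $i$
\[
\Lambda_i(\nu)=\Lambda_i(\eta)\qquad\text{and}\qquad h_i(\nu)=\min\{h(\nu),\Lambda_i(\nu)\}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{rmp}(3) the exponents $\chi_j^0$ are distinct. Choose $\eps>0$ so that consecutive ones differ by at least $10\eps$. Let $c$ be a constant for which Lemma \ref{rmp}(1) holds for all the families $(\wedge^iA_a)$ and $(\wedge^iA_a^\top)$, and let $\delta<c/4$. Consider a set of words of length $n$, which may depend on $(\om^-,W)$, with total $p$-weight at most $2^{-cn}$. By \eqref{event}, the $\nu$-probability that $\om|n$ belongs to this set is at most
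\begin{equation}\label{half}
\frac{n\delta+1}{cn}<\frac12\qquad\text{for large }n.
\end{equation}
By the ergodic theorems of Birkhoff and Kingman, both $\Lambda_i(\nu)$ and $\Lambda_i(\eta)$ are therefore within $\eps$ of $\Lambda_i^0$. So consecutive exponents of $\eta$ differ by at least $6\eps$. Lemma \ref{osel} now shows that $\Lambda_i(\nu)=\Lambda_i(\eta)$ and $W^i=W^i(\om^-)$. In particular $h(\nu)$ is the entropy of $\eta$, and $h_i(\nu)=h_i(\eta)$.

We next show that $\eta$ is non-degenerate. Suppose that a unit vector $\zeta(\om^+)$ is almost surely orthogonal to $\xi_i(\om^-)$. Then it is a combination of the wedges $e_{j_1}\wedge\dots\wedge e_{j_i}$ other than $e_1\wedge\dots\wedge e_i$. Each vector $A_{\om_{-n}}\cdots A_{\om_{-1}}e_j$ decays at rate at least $\chi_j(\eta)$. So $\wedge^i(A_{\om_{-n}}\cdots A_{\om_{-1}})\zeta$ almost surely decays at rate at least $\Lambda_i(\eta)+6\eps\geq\Lambda_i^0+5\eps$. However, $H_\eta(\om_{-n}\dots\om_{-1}\mid\om^+)=nh(\nu)$. Thus \eqref{half} also applies to this word and to sets depending on $\om^+$, and we have a contradiction with Lemma \ref{rmp}(1).

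Finally, choose a word $w$ with $S_w(F)\subset\mathcal O$. If the cylinder of $w$ is $\eta$-null, then $|w|(L(\nu)-h(\nu))\geq-\log(1-p_w)$. We exclude this by decreasing $\delta$. By ergodicity $w$ then occurs in $\om_1\om_2\dots$ almost surely, so $X\circ\sigma\in\mathcal O$. Hence $\om_0$ is the unique letter $a$ with $X\in S_a(\mathcal O)$, and $h_d(\eta)=h(\nu)$. Theorem \ref{ergodic} completes the proof.
\end{proof}

The second estimate holds for every IFS. It turns an arbitrary sequence $\rho_N$ of probability measures on $\cI^{\mathbb N}$ into invariant measures. Fix a subspace $U$ of dimension $m$, and let $\alpha^U_1(u)\geq\dots\geq\alpha^U_m(u)$ be the singular values of $A_u^\top|_U$. Define stopping times
\[
k_j=\min\big\{k:\alpha_j^U(\om|k)\leq2^{-N+2\sqrt N}\big\}\quad(1\leq j\leq m),\qquad k_{m+1}=0 .
\]
Then $k_m\leq\dots\leq k_1=O(N)$. Roughly speaking, between the times $k_{i+1}$ and $k_i$ the set $P_US_{\om|k}(F)$ is longer than $2^{-N}$ in $i$ directions. Let $\mathbf u=\om|k_1$.

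Let $\om$ have law $\rho_N$, and extend it to negative positions by a fixed letter. Let $W$ be an independent random flag for which $W^m=U$, the flag $W^1\subset\dots\subset W^{m-1}$ is uniformly distributed in $U$, and the larger subspaces are fixed. After passing to a subsequence of any given sequence of values of $N$, the weak limits
\[
\nu_i=\lim_N\frac1N\,\E\sum_{k_{i+1}\leq k<k_i}\delta_{T^k(\om,W)}\qquad(1\leq i\leq m)
\]
exist. They are $T$-invariant, because each sum runs over an interval.

\begin{prop}\label{occupation}
Along this subsequence the following hold.
\begin{itemize}
\item[(1)] $\sum_{i\geq j}\chi_j(\nu_i)=1$ for each $j\leq m$.
\item[(2)] After division by $N$, the expectations of $|\mathbf u|$, $-\log p_{\mathbf u}$ and $-\log(\alpha_1^U\cdots\alpha_j^U)(\mathbf u)$ converge to $\sum_i\|\nu_i\|$, $\sum_iL(\nu_i)$ and $\sum_i\Lambda_j(\nu_i)$ respectively.
\item[(3)] $\limsup N^{-1}H(\mathbf u)\leq\sum_ih(\nu_i)$ and $\limsup N^{-1}H(\mathbf u\mid Q_N)\leq\sum_i\big(h(\nu_i)-h_i(\nu_i)\big)$.
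\item[(4)] For every $\beta\geq1$,
\[
\liminf\frac{H(Q_N)+\beta\,\KL(\rho_N\|\bp)}N\geq\sum_{i=1}^m\Big(h_i(\nu_i)+\beta\big(L(\nu_i)-h(\nu_i)\big)\Big).
\]
\end{itemize}
\end{prop}

\begin{proof}
The factor by which $A_u^\top$ multiplies volume on $W^i$ is at most $(\alpha^U_1\cdots\alpha^U_i)(u)$. It is at least this product times the modulus of the inner product between a unit vector of $\wedge^iW^i$ and the wedge of the first $i$ right singular vectors of $A_u^\top|_U$. That modulus is less than $t$ with probability $O(t^c)$, for some $c>0$ depending only on $d$. So, on an event $G$ of probability $1-O(N2^{-c\sqrt N})$, we have
\begin{equation}\label{generic}
0\leq\sum_{l<k}\lambda_i(T^l(\om,W))+\log(\alpha_1^U\cdots\alpha_i^U)(\om|k)\leq\sqrt N\qquad(k\leq k_1,\ i\leq m).
\end{equation}
The complement of $G$ contributes $o(N)$ to all the expectations below. Parts (1) and (2) follow from \eqref{generic} and the continuity of $\lambda_j$, since $-\log\alpha^U_j(\om|k_j)=N+O(\sqrt N)$.

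For (3), write $W_k=A_{\om|k}^\top W$. Suppose that $G$ occurs and that $k_{i+1}\leq k<k_i$. By \eqref{generic}, the least singular value of $A_{\om|k}^\top$ on $W^i$ is at least $2^{-\sqrt N}\alpha_i^U(\om|k)\geq2^{-N+\sqrt N}$. Let $x_Q$ be the centre of $Q_N$, and let $\hat x_k=P_{W_k^i}S_{\om|k}^{-1}(x_Q)$. A unit vector $w\in W_k^i$ equals $A_{\om|k}^\top w_0$ with $w_0\in U$ and $|w_0|\leq2^{N-\sqrt N}$, and
\[
\langle w,\hat x_k-X\circ\sigma^k\rangle=\langle w_0,x_Q-P_UX\rangle .
\]
Therefore
\begin{equation}\label{estimate}
\big|\hat x_k-P_{W_k^i}(X\circ\sigma^k)\big|=O(2^{-\sqrt N}).
\end{equation}

Fix $\eps>0$. By approximating the conditional law of $\om_0$, we find probability vectors $K_i(\,\cdot\mid\om^-,W,x)$ on $\cI$ which are bounded away from $0$, are uniformly continuous in $(\om^-,W,x)$, and satisfy
\[
-\int\log K_i(\om_0\mid\om^-,W,P_{W^i}X)\,d\nu_i\leq h(\nu_i)-h_i(\nu_i)+\eps .
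\]
The index $i(k)$ with $k_{i(k)+1}\leq k<k_{i(k)}$, the flag $W_k$ and the point $\hat x_k$ are all determined by $(\om|k,W,Q_N)$. So, for fixed $(W,Q_N)$, the product
\[
\prod_{k<k_1}K_{i(k)}\big(\om_k\mid(\sigma^k\om)^-,W_k,\hat x_k\big)
\]
is a probability distribution on the stopped words. By Gibbs' inequality, $H(\mathbf u\mid Q_N)=H(\mathbf u\mid Q_N,W)$ is at most the expectation of minus its logarithm. By \eqref{estimate} and weak convergence, this expectation is at most $N\sum_i(h(\nu_i)-h_i(\nu_i)+\eps)+o(N)$. The bound for $H(\mathbf u)$ is proved in the same way, with vectors $K_i$ which do not depend on $x$.

Finally, $H(Q_N)\geq H(\mathbf u)-H(\mathbf u\mid Q_N)$ and $\KL(\rho_N\|\bp)\geq-\E\log p_{\mathbf u}-H(\mathbf u)$. Hence
\[
H(Q_N)+\beta\,\KL(\rho_N\|\bp)\geq-\beta\,\E\log p_{\mathbf u}-(\beta-1)H(\mathbf u)-H(\mathbf u\mid Q_N),
\]
and (4) follows from (2) and (3).
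\end{proof}

For the rest of this section we assume $(\star)$ and the SOSC, fix $U$, and write $s_j=s_j(q)$. The case $q=1$ of Theorem \ref{main} is trivial.

\subsection{The case $q>1$}

Put $\beta=q/(q-1)$. Let $\delta$ be as in Proposition \ref{near}, and choose $q_0>1$ so that $\beta\delta\geq d\chi_{\max}$ whenever $1<q<q_0$. We claim that, for such $q$, every invariant measure $\nu$ and every $i$ satisfy
\begin{equation}\label{local}
h_i(\nu)+\beta\big(L(\nu)-h(\nu)\big)\geq\sum_{j\leq i}s_j\chi_j(\nu).
\end{equation}
We may assume that $\nu$ is an ergodic probability measure. If $L(\nu)-h(\nu)\geq\delta$, the left side is at least $d\chi_{\max}$ and we are done. Otherwise, by Proposition \ref{near}, $h_i(\nu)$ equals $\Lambda_i(\nu)$ or $h(\nu)$. In the first case \eqref{local} holds because $s_j\leq1$. In the second case let $\eta$ be the marginal of $\nu$, and let $s<d_q$. Jensen's inequality gives
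\[
H_\eta(\om|n)-qnL(\nu)-(q-1)\E_\eta\log\phi^s(\om|n)\leq\log\Phi_n(s,q)\leq O(1).
\]
Divide by $n$, let $n\to\infty$, and then let $s\uparrow d_q$. Since $\nu$ and $\eta$ have the same entropy and exponents, we obtain $qL(\nu)-h(\nu)\geq(q-1)\sum_{j\leq d}s_j\chi_j(\nu)$. This implies \eqref{local}, because $h+\beta(L-h)=(qL-h)/(q-1)$.

By Lemma \ref{gibbs} there are measures $\rho_N$ with
\[
\frac{\log M_N(P_U\mu,q)}{1-q}=H_{\rho_N}(Q_N)+\beta\,\KL(\rho_N\|\bp).
\]
Apply Proposition \ref{occupation} along a sequence which realises $\underline D_q(P_U\mu)$. Parts (4) and (1), together with \eqref{local}, give
\[
\underline D_q(P_U\mu)\geq\sum_{i=1}^m\sum_{j\leq i}s_j\chi_j(\nu_i)=s_1+\dots+s_m=\min\{m,d_q\}.
\]

Conversely, $\overline D_q(P_U\mu)\leq\min\{m,\overline D_q(\mu)\}$, since $P_U$ is Lipschitz and has rank $m$. If $d_q<s\leq d$, then $\Phi_n(s,q)\geq1$ for some $n$; otherwise $\Phi_n(s',q)$ would decay exponentially for all $s'<s$. So $\overline D_q(\mu)\leq d_q$ by Lemma \ref{cover}. \hfill\qed

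\subsection{The lower bound for $q<1$}

Let $0\leq q<1$. By Lemma \ref{gibbs},
\begin{equation}\label{maxform}
\frac{\log M_N(P_U\mu,q)}{1-q}=\max_\rho\big\{H_\rho(Q_N)-\kappa\,\KL(\rho\|\bp)\big\}.
\end{equation}
We use a different Bernoulli measure in each range of scales, as is done for sponges in \cite{DasSimmons, Kolossvary}. Fix $\eps>0$. For $i\leq m$ choose $\eta_i\in\mathcal B$ at which the quotient in \eqref{defs} exceeds $s_i-\eps$. By taking product measures we may give the $\eta_i$ a common word length. We then pass to the corresponding iterate of the IFS, so that they are probability vectors on $\cI$. This changes neither $\mu$ nor the quotients.

Define $t_m,\dots,t_1$ by $\sum_{i\geq j}t_i\chi_j(\eta_i)=1$ for $j=m,\dots,1$. They are non-negative because $\chi_j\leq\chi_{j+1}$. Let $\rho_N$ be the product measure which uses $\eta_m$ for the first $\lfloor t_mN\rfloor$ letters, then $\eta_{m-1}$ for $\lfloor t_{m-1}N\rfloor$ letters, and so on down to $\eta_1$, and $p$ thereafter. Then
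\[
\KL(\rho_N\|\bp)=N\sum_it_i\big(L(\eta_i)-h(\eta_i)\big)+O(1).
\]

The product $(\alpha_1^U\cdots\alpha_j^U)(\om|k)$ is at least the volume factor on a fixed $j$-dimensional subspace of $U$. It is at most the product of the norms, on $\wedge^j\R^d$, of the successive stretches of $\om|k$. Apply Lemma \ref{rmp}(1) to each stretch. We find that, up to $o(N)$ in probability and uniformly in $k=O(N)$, each letter with law $\eta_i$ contributes $\chi_j(\eta_i)$ to $-\log\alpha_j^U(\om|k)$. Thus $k_j=N\sum_{i\geq j}t_i+o(N)$ in probability.

It follows that $H(\mathbf u)=N\sum_it_ih(\eta_i)+o(N)$. It also follows that $\nu_i$ has mass $t_i$, and that under $\nu_i$ the letter $\om_0$ has law $\eta_i$ and is independent of $(\om^-,W)$. So Proposition \ref{near}, with $\eta_i$ in place of $p$, applies to almost all the ergodic components of $\nu_i$. It gives $h(\nu_i)=t_ih(\eta_i)$ and $h_i(\nu_i)=t_i\min\{h(\eta_i),\Lambda_i(\eta_i)\}$. By Proposition \ref{occupation}(3),
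\[
H(Q_N)\geq H(\mathbf u)-H(\mathbf u\mid Q_N)\geq N\sum_it_i\min\{h(\eta_i),\Lambda_i(\eta_i)\}-o(N).
\]
Every sequence of values of $N$ has a subsequence along which this holds. Hence
\[
\underline D_q(P_U\mu)\geq\sum_{i=1}^mt_i\Big(\sum_{j\leq i}s_j\chi_j(\eta_i)-\eps\chi_i(\eta_i)\Big)\geq s_1+\dots+s_m-m\eps .
\]
Since $\eps$ was arbitrary, the lower bound follows. \hfill\qed

\subsection{The upper bound for $q<1$}\label{uppersection}

Let $\mathcal K\subset\R^{d+2}$ be the closure of the set of vectors $(h(\eta),L(\eta),\chi_1(\eta),\dots,\chi_d(\eta))$ with $\eta\in\mathcal B$. We use $h$, $L$ and $\chi_j$ to denote the coordinates of $\R^{d+2}$. For any probability vector $\rho$ on $\cI^n$ put
\[
v(\rho)=\frac1n\big(H(\rho),\,-\E_\rho\log p_u,\,-\E_\rho\log\alpha_1(u),\,\dots,\,-\E_\rho\log\alpha_d(u)\big),
\]
and let $\mathcal K_n$ be the set of all these vectors.

\begin{lma}\label{convex}
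Assume $(\star)$. Then $\mathcal K$ is compact and convex, and $\mathcal K_n\to\mathcal K$ in the Hausdorff metric.
\end{lma}

\begin{proof}
Fix $\eps>0$, and take $\ell$ and $c$ for which Lemma \ref{rmp}(3) holds on all the exterior powers. Let $\rho$ be a probability vector on $\cI^n$. By a small perturbation we may assume that its entries are positive. Let $\eta\in\mathcal B$ be the law of $uw$, where $u$ has law $\rho$ and $w$ consists of $\ell$ further independent letters with law $p$. For each $u$ and each unit vector $\xi$, we have $|\wedge^j(A_uA_w)\xi|\geq c\,\|\wedge^jA_u\|$ with probability at least $1-\eps$. The left side is always at least $2^{-O(n+\ell)}$. Applying this to successive blocks, and using submultiplicativity in the other direction, we get
\[
0\leq(n+\ell)\Lambda_j(\eta)+\E_\rho\log\|\wedge^jA_u\|\leq O(\eps(n+\ell))+\log(1/c).
\]
The first two coordinates of $v(\rho)$ are within $O(\ell/n)$ of $h(\eta)$ and $L(\eta)$. Hence $\mathcal K_n$ lies within $O(\eps)$ of $\mathcal K$ for large $n$.

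Conversely, let $\eta,\eta'\in\mathcal B$ and $t\in[0,1]$. Form a random word of length $n$ from independent blocks, with law $\eta$ for the first $tn+O(1)$ letters and law $\eta'$ afterwards. By Lemma \ref{rmp}(1), its vector $v$ converges to the convex combination, with weights $t$ and $1-t$, of the vectors of $\eta$ and $\eta'$. This proves convexity and the remaining inclusion.
\end{proof}

For $\theta\in[0,1]$ and $0\leq i\leq d$, define a linear function on $\R^{d+2}$ by
\[
G_i^\theta=\theta h+(1-\theta)\Lambda_i-\kappa(L-h)-\sum_{j\leq i}s_j\chi_j=(\theta+\kappa)h-\kappa L-\sum_{j\leq i}(s_j+\theta-1)\chi_j .
\]
For $i\geq1$, \eqref{defs} says that $\max_{\mathcal K}\min_\theta G_i^\theta=0$. So $\max_{\mathcal K}G_i^\theta\geq0$ for every $\theta$, and by the minimax theorem there is $\theta_i$ with $G_i^{\theta_i}\leq0$ on $\mathcal K$. Both statements also hold for $i=0$, with $\theta_0=0$. Now
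\[
G_i^\theta=G_{i-1}^\theta+(1-\theta-s_i)\chi_i .
\]
Evaluate this with $\theta=\theta_i$ at a point where $G_{i-1}^\theta\geq0$, and with $\theta=\theta_{i-1}$ at a point where $G_i^\theta\geq0$. We obtain
\begin{equation}\label{interlace}
1-\theta_i\leq s_i\leq1-\theta_{i-1}.
\end{equation}
Thus the $\theta_i$ are non-decreasing and $1\geq s_1\geq\dots\geq s_d\geq0$.

Let $\rho$ be any measure in \eqref{maxform}. For $j\leq m$ let $u_j$ be the shortest prefix of $\om$ with $\alpha_j(u_j)\leq2^{-N}$, and let $u_{m+1}$ be the empty word. Write $u_i=u_{i+1}w_i$, and put
\[
H_i=H_\rho(w_i\mid u_{i+1}),\qquad\Delta_{il}=\E_\rho\big[\log\alpha_l(u_{i+1})-\log\alpha_l(u_i)\big].
\]
For $l<j\leq m+1$ we have
\begin{equation}\label{telescope}
\sum_{l\leq i<j}\Delta_{il}=N+\E_\rho\log\alpha_l(u_j)+O(1).
\end{equation}
The set $P_US_{u_j}(F)$ meets $O\big(\prod_{l<j}2^N\alpha_l(u_j)\big)$ cubes of $\mathcal D_N$. So, for each $1\leq j\leq m+1$,
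\[
H_\rho(Q_N)\leq H_\rho(u_j)+H_\rho(Q_N\mid u_j)\leq\sum_{i\geq j}H_i+\sum_{i<j}\sum_{l\leq i}\Delta_{il}+O(1).
\]
Average these inequalities with weights $\theta_j-\theta_{j-1}$ for $j\leq m$, and $1-\theta_m$ for $j=m+1$. We also have $\KL(\rho\|\bp)\geq\sum_i(-\E_\rho\log p_{w_i}-H_i)$. Using \eqref{telescope} with $j=m+1$, we obtain
\begin{multline*}
H_\rho(Q_N)-\kappa\,\KL(\rho\|\bp)-N\sum_{l\leq m}s_l\\
\leq\sum_{i=1}^m\Big[(\theta_i+\kappa)H_i+\kappa\,\E_\rho\log p_{w_i}-\sum_{l\leq i}(s_l+\theta_i-1)\Delta_{il}\Big]+O(1).
\end{multline*}
By \eqref{interlace}, the coefficients $s_l+\theta_i-1$ with $l\leq i$ are non-negative and non-increasing in $l$. By submultiplicativity, $\sum_{l\leq r}\Delta_{il}\geq-\E_\rho\log\|\wedge^rA_{w_i}\|$ for every $r$. So the $i$th bracket does not decrease if we replace each $\Delta_{il}$ by $-\E_\rho\log\alpha_l(w_i)$. Also, since $|w_i|=O(N)$, we have $H_i\leq H_\rho(w_i\mid|w_i|)+O(\log N)$.

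The bracket is therefore at most $O(\log N)$ plus an average, over lengths $n=O(N)$, of terms $nG_i^{\theta_i}(v)$ with $v\in\mathcal K_n$. By Lemma \ref{convex} and the choice of $\theta_i$, this is at most $o(N)$, uniformly in $\rho$. Hence $\overline D_q(P_U\mu)\leq s_1+\dots+s_m$, and Theorem \ref{main} is proved. \hfill\qed

\section{Proof of Proposition \ref{closed}}\label{closedproof}

We use Lemma \ref{convex} and \eqref{interlace}, which require only $(\star)$.

\medskip\noindent(1) The normalised logarithm of the $n$th sum is the maximum over $\mathcal K_n$ of $h-rL-\sum_{j\leq i}(1-rc_j)\chi_j$. By Lemma \ref{convex} it converges to the maximum over $\mathcal K$. Substitute
\[
r=\frac\kappa{\kappa+\theta},\qquad c_j=\frac{1-(1-q)s_j}q .
\]
Then $\theta\in[0,1]$ corresponds to $r\in[q,1]$, and the linear function above becomes $G_i^\theta/(\theta+\kappa)$. By the minimax theorem, $s_i$ is the least number for which $G_i^\theta\leq0$ on $\mathcal K$ for some $\theta$. This is the stated description of $c_i$, and $(1-q)s_j=1-qc_j$.

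\medskip\noindent(2) Let $k=\lfloor\dim_{\mathrm L}\mu\rfloor$. Taking $\eta=p$ in \eqref{defs} and using \eqref{interlace}, we get $s_1=\dots=s_k=1$. By Lemma \ref{convex}, for an integer $0\leq l<d$ and $t\in[0,1]$,
\begin{equation}\label{growth}
\lim_n\frac1n\log\Phi_n(l+t,q)=(1-q)\max_{\mathcal K}\big\{h-\kappa(L-h)-\Lambda_l-t\chi_{l+1}\big\},
\end{equation}
and this is strictly decreasing in $l+t$. If $k=d$, evaluation at $p$ shows that $d_q=d$, as required.

Suppose that $k<d$, so that $H(p)<\Lambda_{k+1}^0$. If $\eta\in\mathcal B$ and $L(\eta)-h(\eta)$ is small, then the $\Lambda_j(\eta)$ are close to the $\Lambda^0_j$, by the argument leading to \eqref{half}. The letter frequencies of $\eta$ are close to $p$ by Pinsker's inequality, so $L(\eta)$ and $h(\eta)$ are close to $H(p)$. Hence, for $q$ close to $1$, we have $h<\Lambda_{k+1}$ at all points of $\mathcal K$ with $\kappa(L-h)\leq\log|\cI|$. At all other points $h-\kappa(L-h)<0$. Since $s_i\geq0$, we may therefore replace $\min\{h,\Lambda_i\}$ by $h$ in \eqref{defs} for every $i>k$. It follows that \eqref{growth} vanishes for $l=k$ and $t=s_{k+1}$, and that $s_i=0$ for $i>k+1$. Thus $d_q=k+s_{k+1}$, and the result follows. \hfill\qed

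\section{Proofs concerning differentiability}\label{diffproof}

In this section the IFS is arbitrary and $U=\R^d$. Taking $\rho=\bp$ in Lemma \ref{gibbs} gives
\begin{equation}\label{trivial}
\overline D_q(\mu)\leq\dim\mu\quad(q>1),\qquad\underline D_q(\mu)\geq\dim\mu\quad(q<1).
\end{equation}

\subsection{Proof of Theorem \ref{right}}

Suppose that $\underline D_q(\mu)<\alpha$ for all $q>1$. By \eqref{trivial} and monotonicity in $q$, it suffices to show that $\alpha\geq\dim\mu$. Apply Lemma \ref{gibbs} along a sequence $q\downarrow1$. We obtain a sequence $N\to\infty$ and measures $\rho_N$ with
\[
H_{\rho_N}(Q_N)\leq\alpha N\qquad\text{and}\qquad\KL(\rho_N\|\bp)=o(N).
\]
Let $\nu_1,\dots,\nu_d$ be as in Proposition \ref{occupation}. Part (4) holds for every $\beta\geq1$. Hence $\alpha\geq\sum_ih_i(\nu_i)$, and $L=h$ on almost every ergodic component of each $\nu_i$. These components therefore have marginal $p^{\mathbb Z}$.

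It remains to identify their flags. Let $\eps>0$. The length $|\mathbf u|$ is comparable to $N$, so by Lemma \ref{rmp}(2) the event
\[
-\log\|\wedge^jA_{\mathbf u}\|>(\Lambda_j^0+\eps)|\mathbf u|
\]
has exponentially small $\bp$-measure. By \eqref{event}, its $\rho_N$-measure tends to $0$. Proposition \ref{occupation}(2) now gives $\sum_i\Lambda_j(\nu_i)\leq\Lambda_j^0\sum_i\|\nu_i\|$. But almost every component has $\Lambda_j\geq\Lambda_j^0$, by Lemma \ref{osel}. So almost every component has $\Lambda_j=\Lambda_j^0$ for all $j$, and satisfies $W^j=W^j(\om^-)$ whenever $\chi_j^0<\chi_{j+1}^0$.

Proposition \ref{occupation}(1) becomes $\chi_j^0\sum_{i\geq j}\|\nu_i\|=1$. Thus
\[
\|\nu_i\|=\frac1{\chi_i^0}-\frac1{\chi_{i+1}^0},\qquad\text{where }\frac1{\chi_{d+1}^0}=0 .
\]
This vanishes unless $i$ is one of the indices $i_1,\dots,i_r$ of Theorem \ref{feng} for $p^{\mathbb Z}$. For those indices $h_i(\nu_i)=\|\nu_i\|\,h_i(p^{\mathbb Z})$. Summing by parts and using Theorem \ref{feng}, we obtain
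\[
\alpha\geq\sum_{l=1}^rh_{i_l}(p^{\mathbb Z})\Big(\frac1{\chi^0_{i_l}}-\frac1{\chi^0_{i_l+1}}\Big)=\sum_{l=1}^r\frac{h_{i_l}(p^{\mathbb Z})-h_{i_{l-1}}(p^{\mathbb Z})}{\chi^0_{i_l}}=\dim\mu ,
\]
as required. \hfill\qed

\subsection{Proof of Corollary \ref{diff}}

By Theorem \ref{right} and \eqref{trivial}, it is enough to show that $\limsup_{q\uparrow1}\overline D_q(\mu)\leq\dim_{\mathrm L}\mu$. This is clear if $\dim_{\mathrm L}\mu=d$. Otherwise let $\dim_{\mathrm L}\mu<s\leq d$, and choose $n$ such that
\[
\sum_{|u|=n}p_u\big(\log p_u-\log\phi^s(u)\big)>0 .
\]
This says that $q\mapsto\Phi_n(s,q)$ has positive derivative at $q=1$, where its value is $1$. So $\Phi_n(s,q)\leq1$ for all $q<1$ close to $1$, and Lemma \ref{cover} gives $\overline D_q(\mu)\leq s$ for these $q$. \hfill\qed

\end{document}
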